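\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\e{{\varepsilon}}
\newcommand\la{\lessapprox}
\newtheorem{thm}{Theorem}
\newtheorem{rmq}{Remark}[section]
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Bochner--Riesz means on the disc and on the 3D ball]{Bochner--Riesz means for the Dirichlet Laplacian on the disc and on the 3D ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, for every $1\leq p\leq\infty$, the critical index for $L^p$ summability of Dirichlet eigenfunction expansions on the disc and on the three dimensional ball. On the disc the Bochner--Riesz conjecture holds with its Euclidean exponents, even though gliding rays cause losses in dispersion, Strichartz and spectral cluster estimates. In dimensions $d\geq3$ the conjecture fails on every smooth bounded domain. On the 3D ball the critical index is $\max\{\kappa/2,\,3\kappa-1/2\}$, where $\kappa=|1/2-1/p|$. The proofs rest on an exact expansion over reflected waves, whose number is allowed to exceed any given power of the frequency.
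\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Omega\subset\R^d$, $d\geq2$, be a smooth bounded domain. Let $(e_j)$ be an orthonormal basis of $L^2(\Omega)$ with
\[
-\Delta e_j=\lambda_j^2e_j\ \text{ in }\Omega,\qquad e_j=0\ \text{ on }\partial\Omega,
\]
and set $\Lambda=\sqrt{-\Delta}$. The Bochner--Riesz means of order $\delta$ are
\[
S^\delta_\lambda f=\sum_{\lambda_j<\lambda}\Big(1-\frac{\lambda_j^2}{\lambda^2}\Big)^{\delta}\langle f,e_j\rangle e_j .
\]
The critical index $\delta_\Omega(p)$ is the infimum of those $\delta>0$ for which $S_\lambda^\delta$ is bounded on $L^p(\Omega)$ uniformly in $\lambda$. For $p<\infty$, such a bound is equivalent to $S^\delta_\lambda f\to f$ in $L^p$ for all $f\in L^p$.

On $\R^d$, the Bochner--Riesz conjecture states that the critical index is
\begin{equation}\label{eucl}
\max\Big\{0,\ d\kappa-\frac12\Big\},\qquad \kappa=\Big|\frac12-\frac1p\Big| .
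\end{equation}
For $d=2$ this is the theorem of Carleson and Sj\"olin \cite{CS,Ho}. For $d=3$ it was proved for $p\geq10/3$ in \cite{Lee}. After a series of improvements, a proof for all $p$ was recently announced in \cite{OAI}, which we do not use. On a closed manifold, Sogge \cite{So87} obtained \eqref{eucl} for $p\geq 2(d+1)/(d-1)$ from $L^2\to L^p$ bounds for spectral clusters. On the round two dimensional sphere he obtained it for all $p$ \cite{So86}.

Near a convex part of a boundary, a ray with a small angle of incidence $\theta$ stays in a layer of width $\theta^2$ and is reflected about $1/\theta$ times per unit of time. Ivanovici, Lebeau and Planchon proved that such rays cause losses in dispersion \cite{Annals} (see \cite{ILLP} for general strictly convex domains) and in Strichartz estimates \cite{ILP4}. In \cite{ILP3} they recovered part of the loss on the Friedlander model of the disc, by writing the wave as an exact sum over reflections and averaging in time. Gallery modes also cause losses for spectral clusters \cite{Gr,SS}.

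For summability, Sogge \cite{So02} proved that $\delta_\Omega(p)\leq(d-1)/2$ for all $1\leq p\leq\infty$. The cluster estimates of Smith and Sogge \cite{SS} give \eqref{eucl} for $p\geq8$ if $d=2$, and for $p\geq5$ if $d=3$. Because of gallery modes, this route cannot reach \eqref{eucl} below $p=8$ and $p=22/5$ respectively. On the ball, sharp results exist in the mixed norms $L^p_{\rm rad}L^2_{\rm ang}$ \cite{BC} and for Bessel functions of a fixed order \cite{CR}; see \cite{AB} for an account of $L^p$ convergence on the disc. As far as we know, $\delta_\Omega(p)$ had not been determined for all $p$ on the disc or on any ball. We do so in dimensions two and three.

\begin{thm}\label{thm1}
Let $\Omega$ be the unit disc. For all $1\leq p\leq\infty$,
\[
\delta_\Omega(p)=\max\Big\{0,\ 2\kappa-\frac12\Big\}.
\]
In particular, for $4/3\leq p\leq4$, the means of every positive order converge in $L^p$.
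\end{thm}

\begin{thm}\label{thm2}
Let $\Omega$ be the unit ball of $\R^3$. For all $1\leq p\leq\infty$,
\[
\delta_\Omega(p)=\max\Big\{\frac\kappa2,\ 3\kappa-\frac12\Big\}.
\]
In particular, for $p>2$, the index is the Euclidean one if and only if $p\geq10/3$.
\end{thm}

No choice of domain removes the new term $\kappa/2$.

\begin{thm}\label{thm3}
Let $\Omega\subset\R^d$ be any smooth bounded domain. Then $\delta_\Omega(p)\geq d\kappa-1/2$. If $d\geq3$, then also $\delta_\Omega(p)\geq\kappa/2$, so that the index differs from \eqref{eucl} for $2<p<2(2d-1)/(2d-3)$.
\end{thm}

The first inequality in Theorem \ref{thm3} is classical. The three theorems show that, for $d=2,3$ and for every $p$, the ball has the smallest critical index among smooth bounded domains. For comparison, the bound given by \cite{SS} on the disc at $p=4$ is $1/6$, where we obtain $0$. We do not treat the endpoint $\delta=\delta_\Omega(p)$, and we leave open the exact index of the ball for $d\geq4$.

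Pointwise bounds on reflected waves are not suited to this problem. They are spoiled by caustics, and the singularity of the multiplier brings in the wave flow over times that are arbitrary powers of $\lambda$. We proceed as follows.
\begin{itemize}
\item We start from the Bessel counterpart of the Airy--Poisson formula of \cite{ILP3}, and from the same dyadic decomposition in the angle of incidence. The wave reflected $N$ times involves the $N$-th power of a unitary multiplier $V$ on $S^{d-1}$.
\item On the disc, we interpolate these powers by a group $V^\beta$, $\beta\in\R$, and use $\beta$ as a time variable. Oscillatory integral estimates in $L^4$ lose only logarithms, so they can be composed. Three of them control the average over any number of reflections.
\item On the ball, the bilinear restriction theorem \cite{Tao} reduces the problem to the volume filled by a wave packet of aperture $s$. At $p=10/3$ a volume $s$ is affordable, instead of the volume $s^2$ of a tube. Conservation of angular momentum gives exactly this for all times, except near diameters, where we also use the spacing of the zeros of Bessel functions.
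\item A curved mirror sends the rays of a hyperplane to rays that fill an open set. This produces, in a flat domain, the compression that Minicozzi and Sogge \cite{MS} found for certain curved metrics, and gives Theorem \ref{thm3}.
\end{itemize}

We write $A\lesssim B$ for $A\leq CB$, and $A\sim B$ if also $B\lesssim A$. We write $A\la B$ if $A\leq C_\eta\lambda^\eta B$ for every $\eta>0$. A quantity is \emph{negligible} if it is $O(\lambda^{-k})$ for all $k$. It is negligible \emph{unless} $A\la B$ if it is negligible where $A\geq\lambda^\eta B$, for every $\eta>0$. A function is \emph{smooth at scale} $q$ if its derivatives of order $k\geq0$ are $O(q^{-k})$.

\section{Spectral multipliers on the ball: spectral analysis and reflected waves}

For $\nu\in\R$ and $z>0$, write the Hankel function as $H^{(1)}_\nu(z)=A_\nu(z)e^{iL_\nu(z)}$, with $A_\nu>0$ and $L_\nu(0^+)=-\pi/2$ for $\nu\geq0$. Then
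\begin{equation}\label{hankel}
J_\nu=A_\nu\cos L_\nu,\qquad A_\nu^2L_\nu'=\frac2{\pi z},\qquad A_{-\nu}=A_\nu,\qquad L_{-\nu}=L_\nu+\pi\nu .
\end{equation}
For $\nu\geq0$, the $k$-th positive zero $j_{\nu,k}>\nu$ of $J_\nu$ solves $L_\nu(j_{\nu,k})=(k-\frac12)\pi$. We use two classical facts from \cite[Chapter VIII]{Wa}.

\begin{lemma}\label{debye}
Let $|\nu|<z$ and $\vartheta=(1-|\nu|/z)^{1/2}$. If $z\vartheta^3\geq1$, then
\[
L_\nu(z)=\sqrt{z^2-\nu^2}-\nu\arccos\frac\nu z-\frac\pi4+B(\nu,z),\qquad
|\partial^\alpha_{\nu,z}B|\leq C_\alpha(z\vartheta^3)^{-1}(z\vartheta^2)^{-|\alpha|}.
\]
For $\nu\geq0$ and $0<t\leq1$,
\begin{equation}\label{kapteyn}
|J_\nu(\nu t)|\leq\Big(\frac{t\,e^{\sqrt{1-t^2}}}{1+\sqrt{1-t^2}}\Big)^\nu\leq e^{-\nu(1-t^2)^{3/2}/3}.
\end{equation}
\end{lemma}

The first statement is Debye's expansion. The bounds on derivatives come with it: in the integral $\pi iH^{(1)}_\nu(z)=\int_{-\infty}^{\infty+i\pi}e^{z\sinh t-\nu t}dt$, rescaling $t$ by $\vartheta$ gives a non degenerate saddle point, with large parameter $z\vartheta^3$ and smooth dependence on $(\nu,z)$ at scale $z\vartheta^2$.

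\subsection{Spectral analysis of the ball}
Until Section \ref{counter}, $\Omega$ is the unit ball and $d\in\{2,3\}$. Let $Y$ be a normalized spherical harmonic of degree $\ell$, and let $\nu=\ell+d/2-1$. For $d=2$ we take $Y=e^{i\ell\alpha}/\sqrt{2\pi}$, with $\nu=\ell\in\Z$. By \eqref{hankel}, the normalized eigenfunctions are
\begin{equation}\label{eig}
e(x)=\Big(\frac{\pi j}{L'_\nu(j)}\Big)^{1/2}|x|^{1-d/2}J_\nu(j|x|)\,Y\Big(\frac x{|x|}\Big),\qquad J_\nu(j)=0,\quad \Lambda e=je .
\end{equation}
A function of $\nu$ acts as a multiplier on $S^{d-1}$, and on functions of $x$ through the angular variable. Set
\[
E_\tau g(x)=\frac{\tau^{(d-1)/2}}{(2\pi)^{d/2}}\int_{S^{d-1}}e^{i\tau x\cdot\omega}g(\omega)\,d\omega,\qquad V_\tau^\beta=e^{2i\beta L_\nu(\tau)}\quad(\beta\in\R).
\]
Then $E_\tau Y=i^\ell\tau^{1/2}|x|^{1-d/2}J_\nu(\tau|x|)Y(x/|x|)$. Functions on $\Omega$ are extended by zero.

\begin{lemma}
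For $G,m\in C_0^\infty(0,\infty)$,
\begin{gather}
\sum_{J_\nu(j)=0}\frac{\pi\, G(j)}{L'_\nu(j)}=\sum_{N\in\Z}(-1)^N\int e^{2iNL_\nu(\tau)}G(\tau)\,d\tau,\label{poisson}\\
m(\Lambda)=\sum_{N\in\Z}(-1)^N\int m(\tau)\,E_\tau V_\tau^NE_\tau^*\,d\tau ,\label{refl}
\end{gather}
the second identity being understood degree by degree.
\end{lemma}
\begin{proof}
The first identity is Poisson's formula in the variable $L_\nu(\tau)$. The second follows from it and \eqref{eig}, with $G(\tau)=\tau m(\tau)J_\nu(\tau|x|)J_\nu(\tau|y|)$.
\end{proof}

The term $N=0$ in \eqref{refl} is the Euclidean multiplier $m(|D|)$.

\begin{rmq}
Expansions such as \eqref{refl} go back to the Debye series of optics. Near $\nu=\tau$, the function $2L_\nu+\pi$ is approximated by the Airy phase $L$ of \cite{ILP3}, and \eqref{poisson} becomes the Airy--Poisson formula. Our parameter $\theta^2$ below is the parameter $\gamma$ of that paper.
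\end{rmq}

\subsection{Localization in frequency, space and angle}\label{reductions}
From now on, until Section \ref{conclusion},
\[
(p,\delta_d)=(4,0)\ \text{ if }d=2,\qquad (p,\delta_d)=\Big(\frac{10}3,\frac1{10}\Big)\ \text{ if }d=3 .
\]
The upper bounds in Theorems \ref{thm1} and \ref{thm2} will follow from the next statement.

\begin{prop}\label{main}
Let $\lambda\geq1$ and $0<M\leq\lambda/2$. Let $m$ be supported in $[\lambda-M,\lambda+M]$ and smooth at scale $M$. Then, for every $\e>0$,
\begin{equation}\label{bump}
\|m(\Lambda)\|_{L^p\to L^p}\leq C_\e(\lambda/M)^{\delta_d+\e}.
\end{equation}
\end{prop}

For $m(|D|)$ on $\R^d$, the bound \eqref{bump} is contained in \cite{CS,Lee}. We call it the Euclidean estimate.

The range $M\geq\lambda^{1-\e_0}$, where $\e_0>0$ is an absolute constant, is treated in Section \ref{flat}. Otherwise we fix $\e\ll\e_0$, take $\lambda$ large, and allow ourselves to lose $\lambda^{C\e}$ with $C$ absolute. If $M\leq\lambda^{-2/\e}$, the bound $O(\lambda^{d/2})$ from $L^2$ to $L^\infty$ suffices. If $1\leq M\leq\lambda^\e$, we split $m$ into $O(\lambda^\e)$ functions with $M=1$. We may therefore assume that
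\[
\lambda^{-2/\e}\leq M\leq1\qquad\text{or}\qquad\lambda^\e\leq M\leq\lambda^{1-\e_0},
\]
and we set $T=\min(1,1/M)$.

Finite speed of propagation will be used in its usual form. Let $F$ be even, smooth at scale $q$ and supported in $|\tau|\lesssim\lambda$. Then the times $|t|\geq\lambda^\eta/q$ give a negligible contribution to
\[
F(\sqrt P)=\frac1{2\pi}\int\hat F(t)\cos(t\sqrt P)\,dt .
\]
Hence the kernel of $F(\sqrt P)$ is negligible unless the distance is $\la1/q$. This applies to $P=-\Delta$ on $\Omega$ and to $P=\nu^2$ on the sphere.

In particular $m(\Lambda)$ acts locally at scale $\lambda^\eta T$. At a larger distance from the boundary it agrees with $m(|D|)$, up to a negligible error. It is thus enough to estimate $1_Qm(\Lambda)1_Q$. Here $Q=\Omega$ if $M\leq1$. If $M\geq\lambda^\e$, then $Q$ is the part of $\Omega$ in a ball of radius $\la T$ centered on $\partial\Omega$.

Finally, let
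\[
\theta_0=\lambda^\e\max\{\lambda^{-1/3},(M/\lambda)^{1/2}\}\ll1 .
\]
We write $m(\Lambda)=m(\Lambda)b_0(\nu)+\sum_b m(\Lambda)b(\nu)$, with $O(\log\lambda)$ terms. The cut-off $b_0$ is even, supported in $|\lambda-|\nu||\lesssim\lambda\theta_0^2$ and smooth at scale $\lambda\theta_0^2$. It is treated in Section \ref{gallery}. Each other cut-off $b$ is supported in $\lambda-|\nu|\sim\lambda\theta^2$ and smooth at scale $\lambda\theta^2$, for some $\theta_0\leq\theta\leq1$. We call this the parametrix regime. There we have
\begin{equation}\label{regime}
\lambda\theta^3\geq\lambda^{3\e},\qquad \lambda\theta^2\geq\lambda^{2\e}M,
\end{equation}
so that Lemma \ref{debye} applies to $L_\nu(\tau)$ on the support of $b(\nu)m(\tau)$, with $\vartheta\sim\theta$.

\section{The parametrix regime in 2D}

In this section $d=2$, and we prove
\begin{equation}\label{goal2}
\|m(\Lambda)b\|_{L^4\to L^4}\la\lambda^\e .
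\end{equation}
By the symmetry $\ell\mapsto-\ell$, we may assume that $b$ is supported where $\ell\geq-\lambda/2$ and $\lambda-\ell\sim\lambda\theta^2$.

We use H\"ormander's form \cite{Ho} of the Carleson--Sj\"olin theorem. Let $\Phi(X,t)$ be real and smooth, with $X\in\R^2$ and $t\in\R$. Assume that $\det(\partial_t\nabla_X\Phi,\partial_t^2\nabla_X\Phi)\neq0$ on the support of $a\in C_0^\infty$. Then, for $R\geq2$,
\begin{equation}\label{horm}
\Big\|\int e^{iR\Phi(X,t)}a(X,t)g(t)\,dt\Big\|_{L^4_X}\leq CR^{-1/2}(\log R)^{1/4}\|g\|_4 .
\end{equation}
The constant is uniform if $\Phi$ and $a$ are bounded in $C^\infty$, the supports are bounded, and the determinant stays away from zero. The following consequence is the well known local smoothing estimate for Schr\"odinger type equations in one dimension.

\begin{lemma}\label{oneD}
Let $\phi(t,\xi)$, real valued, and $a(t,\xi)$ be bounded in $C^\infty$, for $t$ in a bounded interval $I$. Assume that $a$ has bounded support, on which $|\partial_\xi^2\phi|\gtrsim1$ and $|\partial_t\partial_\xi^2\phi|\gtrsim1$. Let $W(t)$ be the Fourier multiplier on $S^1$ with symbol $(e^{iR\phi}a)(t,(\ell-\ell_0)/q)$. Then, uniformly in $R,q>0$ and $\ell_0\in\R$,
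\[
\int_I\|W(t)g\|_4^4\,dt\lesssim\log(2+R)\,\|g\|_4^4 .
\]
For $R\lesssim1$ the two lower bounds are not needed.
\end{lemma}
\begin{proof}
It suffices to prove this on $\R$, as one sees by cutting off a periodic function to longer and longer intervals. On $\R$, modulation and dilation reduce to $\ell_0=0$ and $q=R$. If $R\lesssim1$, the kernel is uniformly integrable. Otherwise, by stationary phase, it is $R^{1/2}e^{iR\Phi(y-y',t)}\tilde a(y-y',t)$ plus a uniformly integrable kernel, and $\tilde a$ has bounded support. If $\xi_c$ is the critical point, then $\nabla_{y,t}\Phi=(\xi_c,\partial_t\phi(t,\xi_c))$ and $|\partial_{y'}\xi_c|\sim1$. So \eqref{horm} applies on each unit interval in $y'$, and we sum the fourth powers.
\end{proof}

\subsection{Localizing waves}
Let $G_N=\int m(\tau)E_\tau V_\tau^Nb\,E_\tau^*\,d\tau$. Its kernel on the angular mode $\ell$ is
\begin{equation}\label{GN}
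b(\ell)\int m(\tau)\,e^{2iNL_\ell(\tau)}J_\ell(\tau|x|)J_\ell(\tau|y|)\,\tau\,d\tau .
\end{equation}

\begin{lemma}\label{numberN}
Let $N_0=\lambda^\e/(M\theta)$. The sum of $(-1)^NG_N$ over $|N|\geq\max(2,N_0)$ is negligible on $\Omega\times\Omega$. If $N_0\leq1$ and $c_1>0$, the kernels of $G_{\pm1}$ are negligible where $\min(|x|,|y|)\leq1-c_1\theta^2$.
\end{lemma}
\begin{proof}
Write $J_\ell(\tau|x|)=\frac1{2\pi}\int_{-\pi}^\pi e^{i\tau\phi}d\gamma$, with $\phi=|x|\sin\gamma-\ell\gamma/\tau$. Since $|x|\leq1$, we have $|\phi''|^2\lesssim\theta^2+|\phi'|$. Hence, where $|\phi'|\gtrsim\theta^2$, each integration by parts gains $(\lambda\theta^3)^{-1}$. By \eqref{regime}, we may insert a cut-off, independent of $\tau$, to $||x|\cos\gamma-\ell/\lambda|\leq c\theta^2$, with $c$ as small as we wish. The error is negligible together with its $\tau$ derivatives. It can be summed over $N$ after two integrations by parts in \eqref{GN}.

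We do the same for $y$, with a variable $\gamma'$. The $\tau$ derivative of the phase in \eqref{GN} is then
\[
2NL_\ell'(\tau)+|x|\sin\gamma+|y|\sin\gamma',\qquad L'_\ell(\tau)=\sqrt{1-\ell^2/\lambda^2}+o(\theta).
\]
On the support, $|x|^2\sin^2\gamma\leq|x|^2-\ell^2/\lambda^2+2c\theta^2$, and likewise for $y$. In both cases of the lemma the derivative is therefore $\gtrsim|N|\theta$ in absolute value. As $M\leq\lambda\theta^2$, each integration by parts in $\tau$ gains $(|N|M\theta)^{-1}\leq\lambda^{-\e}$.
\end{proof}

\subsection{Many reflections: $M\theta\leq\lambda^\e$}
Fix $\tau\in\operatorname{supp}m$ and drop it from the notation. The next proposition compares a wave in the disc with the evolution $V^\beta$ over a fraction of one reflection, in both directions.

\begin{prop}\label{chord}
There is $c>0$ such that
\begin{gather}
\|Eb\,V^{-\beta}g\|_{L^4(\Omega)}\la\|g\|_{L^4(S^1)}\qquad\text{for }|\beta|\leq c,\label{out}\\
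\int_{-c}^c\|V^\beta b\,E^*f\|^4_{L^4(S^1)}\,d\beta\la\theta^4\|f\|^4_{L^4(\Omega)} .\label{in}
\end{gather}
\end{prop}
\begin{proof}
The two operators are adjoint to each other. By Poisson summation in $\ell$, the first has kernel
\[
k_\beta(x,\alpha)=\frac{\tau^{1/2}}{4\pi^2}\int_{\R^2}e^{i(\tau x_1\cos\gamma+\tau x_2\sin\gamma+\ell(\gamma-\alpha)-2\beta L_\ell(\tau))}\,b(\ell)\,d\ell\,d\gamma .
\]
We cut the circle into arcs of length $c\theta$. By rotation invariance, we may consider $|\alpha|\leq c\theta$. Rescale with
\[
\mu=\tau\theta^3,\quad x=(\theta X_1,-1+\theta^2X_2),\quad\alpha=\theta A,\quad\gamma=\theta G,\quad\ell=\tau(1-\theta^2P).
\]
Then $P\sim1$ and $d\ell\,d\gamma=\mu\,dP\,dG$. The phase is $\tau x_1-\tau\alpha+\mu\Psi$, where
\begin{gather*}
\Psi=\Phi_0(X,G)-P(G-A)-\beta h(P),\qquad h(P)=2L_\ell(\tau)/\mu,\\
\Phi_0(X,G)=X_1\frac{\cos\theta G-1}{\theta^2}+X_2\frac{\sin\theta G}\theta+\frac{\theta G-\sin\theta G}{\theta^3}.
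\end{gather*}
By Lemma \ref{debye}, $h$ is bounded in $C^\infty$ and $h''\sim1$.

Integration by parts in $P$ restricts to $|G|\lesssim c$. For $x\in\Omega$ we have $X_1^2\leq2X_2$, so $\partial_G\Psi\gtrsim X_2$ when $X_2$ is large. Hence $k_\beta$ is negligible unless $X$ lies in a fixed bounded set. The corresponding $\theta\times\theta^2$ boxes have bounded overlap as the arc varies, so it suffices to prove \eqref{out} and \eqref{in} for one arc and its box.

At $\beta=0$, the phase $\Psi$ has one critical point in $(G,P)$, namely $G=A$, $P=\partial_G\Phi_0(X,A)$. Its Hessian determinant is $-1$. For small $c$ and $|\beta|\leq c$, stationary phase gives
\[
k_\beta(x,\alpha)=\tau^{1/2}e^{i\tau(x_1-\alpha)}e^{i\mu\Phi(X,A,\beta)}a(X,A,\beta)
\]
up to a negligible error. Here $\Phi$ and $a$ are bounded in $C^\infty$ uniformly in $\theta$, and $\Phi(X,A,0)=\Phi_0(X,A)$.

At $\beta=0$ we compute $\det(\partial_A\nabla_X\Phi,\partial_A^2\nabla_X\Phi)=1$. So \eqref{horm} applies for fixed small $\beta$, with $t=A$. As $dx=\theta^3dX$ and $d\alpha=\theta\,dA$, the norm in \eqref{out} is
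\[
\la\tau^{1/2}\mu^{-1/2}\,\theta\,\theta^{3/4}\theta^{-1/4}=1 .
\]

For \eqref{in}, let $P_c$ be the $P$ coordinate of the critical point. Then $\nabla_{A,\beta}\Phi=(P_c,-h(P_c))$ and $\partial_{X_2}P_c\sim1$. Since $h''\sim1$, we may apply \eqref{horm} for fixed $X_1$, with $(A,\beta)$ as the two variables and $t=X_2$. Minkowski's inequality in $X_1$ then bounds the norm by $\la\tau^{1/2}\mu^{-1/2}\theta^3\theta^{1/4}\theta^{-3/4}=\theta$.
\end{proof}

We now average over the reflections. Let $g=bE^*f$, and let $\tilde b$ be a cut-off like $b$ with $\tilde bb=b$. Write $EV^Ng=E\tilde bV^{-\beta}(V^{N+\beta}g)$, apply \eqref{out}, and integrate over $|\beta|\leq c$. This gives
\[
\sum_{|N|\leq2N_0}\|EV^Ng\|^4_{L^4(\Omega)}\la\int_{|\beta|\leq3N_0}\|V^\beta g\|_4^4\,d\beta .
\]
For $|\beta_0|\leq c$, write $V^\beta g=\tilde bV^{\beta-\beta_0}(V^{\beta_0}g)$. On each dyadic range $|\beta-\beta_0|\sim N_1$, Lemma \ref{oneD} applies with $\phi=t\,h(P)$, $|t|\sim1$ and $R=\mu N_1$. The range $|\beta-\beta_0|\leq1/\mu$ is covered by its last sentence. So the integral is $\la N_0\|V^{\beta_0}g\|_4^4$. We average over $\beta_0$ and use \eqref{in}:
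\begin{equation}\label{average}
\frac1{N_0}\sum_{|N|\leq2N_0}\|EV^Nb\,E^*f\|_{L^4(\Omega)}^4\la\theta^4\|f\|_4^4 .
\end{equation}
Lemma \ref{numberN}, H\"older's inequality in $N$ and integration in $\tau$ now yield
\[
\|m(\Lambda)bf\|_4\la MN_0\theta\|f\|_4=\lambda^\e\|f\|_4 .
\]

\subsection{At most one reflection: $M\theta\geq\lambda^\e$}
Only $G_0$ and $G_{\pm1}$ remain. The multiplier $b$ has a uniformly integrable kernel on $S^1$, so $G_0=m(|D|)b$ is covered by the Euclidean estimate.

For $G_{\pm1}$, Lemma \ref{numberN} lets us assume $|x|,|y|\geq1-c_1\theta^2$, with $c_1$ small. Then Lemma \ref{debye} applies to both Bessel functions in \eqref{GN}, and we expand them by \eqref{hankel}. The amplitude $\tau A_\ell(\tau|x|)A_\ell(\tau|y|)$ is $\theta^{-1}$ times a function smooth at scale $\lambda\theta^2$ in $(\ell,\tau)$ and at scale $\theta^2$ in $|x|$. All the resulting phases have a $\tau$ derivative of size $\gtrsim\theta$, and give negligible terms, except for
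\[
\pm\phi,\qquad\phi=2L_\ell(\tau)-L_\ell(\tau|x|)-L_\ell(\tau|y|)=\Big(\int_{|x|}^1+\int_{|y|}^1\Big)\tau L'_\ell(\tau u)\,du .
\]
Let $t=2-|x|-|y|$. By Lemma \ref{debye}, $\partial_\tau\phi\sim t/\theta$, and each further derivative gains $(\lambda\theta^2)^{-1}$. This last term is therefore negligible unless $t\la\theta/M$.

Now fix $\tau$ and $|y|$. With $P$ as above, Lemma \ref{debye} also gives $\partial_P^2(\tau L_\ell'(\tau u))\sim-\lambda\theta$. On a dyadic range $t\sim t_1$ we can thus apply Lemma \ref{oneD}, with $t/t_1$ as time and $R=\lambda\theta t_1$. The range $\lambda\theta t\leq1$ is again covered by its last sentence. Hence the operator from $L^4$ of the circle of radius $|y|$ to $L^4(\Omega)$ has norm $\la\theta^{-1}(\theta/M)^{1/4}$. We integrate in $|y|$, using H\"older's inequality, and then in $\tau$:
\[
\|G_{\pm1}\|_{L^4\to L^4}\la M\,\theta^{-1}(\theta/M)^{1/4}(\theta/M)^{3/4}=1 .
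\]
This completes the proof of \eqref{goal2}.\qed

\section{The parametrix regime in 3D}

In this section $d=3$ and $\nu=\ell+\frac12$. We sort the cut-offs $b$ into two kinds.
\begin{itemize}
\item \emph{Tangential} cut-offs are supported in $\nu\geq\lambda/10$. For them we set $r=1$.
\item On the remaining range $\nu\leq\lambda/5$ we set $\theta=1$ and decompose further, into \emph{transverse} cut-offs. These are supported in $\nu\sim\lambda r$, with $r$ dyadic, and are smooth at scale $\lambda r$. If $M\leq1$ we go down to $r\sim1/\lambda$. If $M\geq\lambda^\e$ we stop at $r=(\lambda T)^{-1/2}$, and the last cut-off is even and supported in $|\nu|\lesssim\lambda r$.
\end{itemize}
Let $\rho=\min(\theta,T)$. Since $\rho\leq1/M$, it suffices to prove
\begin{equation}\label{goal3}
\|1_Q\,m(\Lambda)b\,1_Q\|_{L^{10/3}\to L^{10/3}}\la(\lambda\rho)^{1/10}.
\end{equation}

\subsection{Localizing waves}
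Formula \eqref{eig} defines the eigenfunctions on all of $\R^3$. Let $\chi$ be radial, equal to $1$ on $\Omega$, supported in $|x|\leq1+\rho\theta$ and smooth at scale $\rho\theta$. Define
\[
Kf=\chi\sum_e m(j)\,b(\nu)\,\langle f,e\rangle_{L^2(\Omega)}\,e .
\]
Then $K$ commutes with rotations, and $Kf=m(\Lambda)bf$ in $\Omega$.

\begin{lemma}\label{ext}
For all $k\geq0$, $\|(\Delta+\lambda^2)^kKf\|_{L^2(\R^3)}\lesssim(\lambda/\rho)^k\|f\|_2$.
\end{lemma}
\begin{proof}
In $\Omega$ this follows from $M\leq1/\rho$. On the shell $1\leq|x|\leq1+\rho\theta$, write $e=e_++e_-$ by splitting $J_\nu$ into Hankel functions. By Lemma \ref{debye}, the radial parts $\phi_\pm$ are $O(1/\theta)$, and $\phi_\pm'/\phi_\pm$ is $\lambda\theta$ times a function smooth at scale $\theta^2$. For a radial function $c$,
\[
(\Delta+\lambda^2)(ce_\pm)=\Big((\lambda^2-j^2)c+c''+2c'\Big(\frac1{|x|}+\frac{\phi_\pm'}{\phi_\pm}\Big)\Big)e_\pm .
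\]
If $c$ is smooth at scale $\rho\theta$, the bracket is $\lambda/\rho$ times another such function, because $\lambda\rho\theta^2\geq1$. The squared $L^2$ norm of $e_\pm$ on the shell is $O(\rho/\theta)$. As $L_\nu'\sim\theta$, the support of $m$ contains $O(1+M\theta)=O(\theta/\rho)$ zeros of $J_\nu$. We conclude by Cauchy--Schwarz over these zeros and orthogonality of the spherical harmonics.
\end{proof}

Let $(\lambda\rho)^{-1/2}\leq s\leq1$, $x_0\in\R^3$ and $v\in S^2$. A \emph{packet} with parameters $(x_0,v,s)$ is a function $\psi$ such that $\hat\psi$ is supported in $|\xi-\lambda v|\lesssim\lambda s$ and
\[
\Big\|\Big(1+\frac{|(x-x_0)\cdot v|}\rho+\frac{|(x-x_0)\wedge v|}{\rho s}\Big)^k\psi\Big\|_{L^2}\leq C_k\qquad\text{for all }k\geq0 .
\]
Since $\lambda\rho s^2\geq1$, this class is preserved, with larger constants, by the components of $(D-\lambda v)/(\lambda s)$. It is also preserved by multiplication by $(x-x_0)\cdot v/\rho$ and by the components of $(x-x_0)\wedge v/(\rho s)$.

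The next lemma is the usual passage from bilinear to linear estimates \cite{TVV,Lee,BG}, stopped before anything is assumed about the source.

\begin{lemma}\label{tubes}
If $\hat U$ is supported in $||\xi|-\lambda|\leq1/\rho$, then
\[
\|U\|_{10/3}^{10/3}\la\lambda^{1/3}\rho^{-5/3}\,\|U\|_2^2\ \sup_\psi\big(s^{-1/2}|\langle U,\psi\rangle|\big)^{4/3},
\]
where the supremum runs over all packets.
\end{lemma}
\begin{proof}
Let $\hat U_1,\hat U_2$ be supported within $O(1/\rho)$ of two caps of the sphere $|\xi|=\lambda$, of angular size $\lesssim s$ and at angular distance $\sim s$. Tao's bilinear theorem for elliptic surfaces \cite{Tao}, rescaled as in \cite{TVV} and integrated over translates of the caps, states that
\[
\|U_1U_2\|_q\lesssim\lambda^{2-3/q}\rho^{-1}s^{2-4/q}\|U_1\|_2\|U_2\|_2\qquad\text{for }q>5/3 .
\]
Interpolating with the trivial bound at $q=1$, we get
\begin{equation}\label{bil}
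\int|U_1U_2|^{5/3}\la\lambda^{1/3}\rho^{-5/3}s^{-2/3}\max_i\|U_i\|_2^{10/3}.
\end{equation}
For $s\sim(\lambda\rho)^{-1/2}$ this holds without any separation, by Bernstein's inequality.

Fix a large integer $n$. Divide each of finitely many coordinate patches of the sphere into nested squares $I$ of side $s=n^{-k}$. Stop at a side $s_0\sim(\lambda\rho)^{-1/2}$ with $\lambda\rho s_0^2\gg1$. Choose a partition of unity $(\varphi_I)$ on the support of $\hat U$, adapted to the smallest squares, with each $\varphi_I$ supported in a ball of radius $O(\lambda s_0)$ and smooth at scale $\lambda s_0$. For a larger square, let $\varphi_I$ be the sum over its descendants. Set $U_I=\varphi_I(D)U$. At each point,
\[
|U_I|\leq C\max_{I'}|U_{I'}|+n^2\max_{I_1,I_2}|U_{I_1}U_{I_2}|^{1/2}.
\]
Here $I',I_1,I_2$ are children of $I$, the last two are separated by at least ten times their side, and $C$ is absolute. We iterate this down to the smallest squares. The cost is at most $\lambda^{\log C/\log n}$, which is acceptable since $n$ is arbitrary.

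For each $I$, tile $\R^3$ by $\rho\times\rho s\times\rho s$ boxes $\mathcal T$ pointing in the direction of $I$. Let $w_{\mathcal T}$ be a real Schwartz weight adapted to $\mathcal T$, at least $1$ on $\mathcal T$, with Fourier support in the dual box. The functions $w_{\mathcal T}U_{I_i}$ satisfy the support conditions of \eqref{bil}, which we apply on each box. At each scale, $\sum_{I,\mathcal T}\|w_{\mathcal T}U_{I_i}\|_2^2\lesssim\|U\|_2^2$. Moreover,
\[
\|w_{\mathcal T}U_{I_i}\|_2=\langle U,\psi\rangle,\qquad\psi=\varphi_{I_i}(D)(w_{\mathcal T}g),\quad\|g\|_2=1 .
\]
This $\psi$ is a packet, because $\varphi_{I_i}$ is smooth at scale $\lambda s_0\geq1/(\rho s)$. Summing over $\mathcal T$, $I$ and the $O(\log\lambda)$ scales proves the lemma.
\end{proof}

The geometry of the ball enters through the following bound.

\begin{prop}\label{packet}
If $\psi$ is a packet with $\operatorname{dist}(x_0,Q)\la T$, then $\|K^*\psi\|_{L^1(Q)}\la(\rho^3s)^{1/2}$.
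\end{prop}

Let us first deduce \eqref{goal3}. Let $f$ be supported in $Q$. Let $w_Q$ be a real Schwartz weight adapted to $Q$, at least $1$ on $Q$, with Fourier support in $|\xi|\leq1/T$. Set $U=w_QKf$. By Lemma \ref{ext}, $\|U\|_2\lesssim\|f\|_2$ and $\hat U$ is negligible outside $||\xi|-\lambda|\leq\lambda^\eta/\rho$. We apply Lemma \ref{tubes} with $\lambda^{-\eta}\rho$ in place of $\rho$. If $\psi$ is one of its packets, then $w_Q\psi$ is a packet for $\rho$, and it is negligible unless $\operatorname{dist}(x_0,Q)\la T$. Proposition \ref{packet} gives
\[
\|Kf\|_{L^{10/3}(Q)}^{10/3}\la(\lambda\rho)^{1/3}\|f\|_2^2\|f\|_\infty^{4/3}.
\]
We apply this to the restrictions of $f$ to its dyadic level sets. The kernel of $K$ is polynomially bounded, so only $O(\log\lambda)$ levels matter, and \eqref{goal3} follows.

The rest of this section proves Proposition \ref{packet}.

\subsection{Conservation of angular momentum}
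Let $w=K^*\psi$. Choose coordinates so that $x_0$ and $v$ lie in the plane $\{x_3=0\}$. If $M\leq1$, take $v=(1,0,0)$. If $M\geq\lambda^\e$, take $x_0$ on the $x_1$ axis. In both cases $|x_2|,|x_3|\la T$ on $Q$ and at $x_0$. Write
\[
x_0\wedge v=(0,0,z_0),\qquad\sigma=|z_0|+s,\qquad(Z_1,Z_2,Z_3)=x\wedge\nabla .
\]
Up to factors $\la1$, the three functions
\begin{equation}\label{three}
\frac{Z_1\psi}{\lambda sT},\qquad\frac{Z_2\psi}{\lambda s},\qquad\frac{(Z_3-i\lambda z_0)\psi}{\lambda s}
\end{equation}
are packets with the same parameters as $\psi$. Iterating, $\|\nu^{2k}\psi\|_2\la(\lambda\sigma)^{2k}$. If $b$ is supported in $\nu\sim\lambda r$, it follows that $w$ is negligible unless
\begin{equation}\label{rsigma}
r\la\sigma .
\end{equation}
For the last transverse cut-off when $M\geq\lambda^\e$, we have $r\leq s$ anyway. We assume \eqref{rsigma} from now on.

Let $\mathfrak m\leq1$ be any number such that $\|K^*\psi'\|_2\la\mathfrak m$ for all packets $\psi'$ with the parameters of $\psi$. By Lemma \ref{ext}, $\mathfrak m=1$ is always allowed. The fields $Z_i$ commute with $K^*$, and $x_1Z_1+x_2Z_2+x_3Z_3=0$. Hence
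\[
-i\lambda z_0\,x_3w=x_1K^*Z_1\psi+x_2K^*Z_2\psi+x_3K^*(Z_3-i\lambda z_0)\psi .
\]
By \eqref{three}, the right hand side has $L^2(Q)$ norm $\la\lambda sT\mathfrak m$. Together with the trivial bound $\|x_3w\|_{L^2(Q)}\la T\mathfrak m$, this gives
\[
\Big\|\Big(1+\frac{\sigma|x_3|}{sT}\Big)w\Big\|_{L^2(Q)}\la\mathfrak m .
\]
Suppose that, in $Q$, the function $w$ is negligible outside a set whose sections $\{x_3={\rm const}\}$ have area $\la\mathcal A$. Then Cauchy--Schwarz yields $\|w\|^2_{L^1(Q)}\la\mathfrak m^2\mathcal A\,sT/\sigma$. It remains to find $\mathfrak m$ and $\mathcal A$ such that
\begin{equation}\label{tocheck}
\mathfrak m^2\,\mathcal A\,T\la\sigma\rho^3 .
\end{equation}

To bound $\mathfrak m$, let $\mathcal L$ be the set of degrees $\ell$ such that $b(\nu)\neq0$ and $J_\nu$ has a zero in the support of $m$. Let $\Pi$ be the projection on these degrees, so that $K^*=K^*\Pi$. We use an inequality of large sieve type.

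\begin{lemma}\label{sieve}
Let $0<t\leq1$, and suppose that every interval of length $1/t$ contains at most $q$ elements of $\mathcal L$. If $\psi$ or $\hat\psi$ is supported in a cone of aperture $t$, then $\|\Pi\psi\|_2^2\lesssim qt\|\psi\|_2^2$.
\end{lemma}
\begin{proof}
The projection $\Pi$ commutes with the Fourier transform. By duality, it is enough to show that $\|g\|^2_{L^2(C_t)}\lesssim qt\|g\|_2^2$ for $g=\Pi g$ on $S^2$, where $C_t$ is a cap of radius $t$.

Every spherical harmonic satisfies $\|Y\|^2_{L^2(C_t)}\lesssim t\|Y\|_2^2$. This is the standard local bound for eigenfunctions (see \cite{So16}); for $t\leq1/\ell$ it follows from $\|Y\|_\infty^2\lesssim\ell\|Y\|_2^2$. A rescaled Fej\'er kernel provides a polynomial $F$ of degree $O(1/t)$, with $F\geq1$ on $C_t$ and $|F|\lesssim(1+\operatorname{dist}(\cdot,C_t)/t)^{-2}$. Then $\|FY\|_2^2\lesssim t\|Y\|_2^2$.

Split $g=\sum g_i$ into blocks of degrees of length $1/t$. Multiplication by $F$ changes degrees by $O(1/t)$, so $\|Fg\|_2^2\lesssim\sum\|Fg_i\|_2^2$. In each block, Cauchy--Schwarz gives $\|Fg_i\|_2^2\lesssim qt\|g_i\|_2^2$.
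\end{proof}

\subsection{Tangential waves}
Here $r=1$, so $1\la\sigma$. By \eqref{kapteyn} and \eqref{regime}, the eigenfunctions involved are negligible unless $|x|\geq\max(1-C\theta^2,1/20)$. We may therefore take $\mathcal A=T\min(T,\theta^2)$.

If $T\leq\theta$, then $\rho=T$, and \eqref{tocheck} holds with $\mathfrak m=1$.

Let $T\geq\theta$, so that $\rho=\theta$. For $\ell\in\mathcal L$, the number $L_\nu(\lambda)$ lies within $O(M\theta)$ of $\frac\pi2+\pi\Z$. By Lemma \ref{debye}, $-\partial_\nu L_\nu(\lambda)\sim\theta$. So an interval of length $1/\theta$ contains $O(1+M)=O(1/T)$ elements of $\mathcal L$. The restriction of $\psi$ to $|x|\geq1/20$ is negligible outside a cone of aperture $\la\theta$. By Lemma \ref{sieve} we may take $\mathfrak m^2=\theta/T$. Then $\mathfrak m^2\mathcal AT\leq T\theta^3\leq\rho^3$, which is \eqref{tocheck}.

\subsection{Transverse waves for $M\leq1$}
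Here $\rho=T=1$ and $v=(1,0,0)$. A ray close to a diameter turns by an angle $\sim r$ on each round trip. As it turns, the wave spreads, but the spectral localization removes a matching part of its mass. Let
\[
q=\max\{1,\min(M/r,\lambda r)\}.
\]
We claim that we may take
\begin{equation}\label{claim}
\mathfrak m^2=\min(1,\sigma q),\qquad\mathcal A=\sigma+1/q .
\end{equation}
The product of these two numbers is at most $2\sigma$, which gives \eqref{tocheck}.

Set $\tilde L_\nu=L_\nu+\pi\nu/2$. By Lemma \ref{debye}, on the support of $b(\nu)m(\tau)$,
\begin{equation}\label{Ltilde}
\partial_\nu\tilde L_\nu(\tau)=\arcsin(\nu/\tau)+O(\lambda^{-2})\sim r,\qquad|\partial_\nu^k\tilde L_\nu(\tau)|\lesssim\lambda^{1-k}\quad(k\geq2).
\end{equation}
For $\ell\in\mathcal L$, the number $\tilde L_\nu(\lambda)$ lies within $O(M)$ of $\frac\pi4\Z$. So an interval of length $1/r$ contains $O(1+M/r)$ elements of $\mathcal L$. As $\mathcal L$ has $O(\lambda r)$ elements in all, this number is $O(q)$. The function $\hat\psi$ is supported in a cone of aperture $O(r+s)$. Lemma \ref{sieve} and \eqref{rsigma} now give the first half of \eqref{claim}.

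For the second half we may assume $q>1$. By \eqref{poisson},
\[
w=\sum_N(-1)^N\int\overline{m(\tau)}\,E_\tau g_{N,\tau}\,d\tau,\qquad g_{N,\tau}=V_\tau^Nb\,E_\tau^*(\chi\psi).
\]
Since $L_\nu'\sim1$ and $|x|\leq2$ on the support of $\chi$, integration by parts in $\tau$ restricts the sum to $|N|\la1/M$.

The function $E_\tau^*(\chi\psi)$ is negligible outside a cap of radius $O(s)$ around $v$. Up to a unimodular constant,
\[
V_\tau^Nb=(-1)^{N\ell}\,e^{2iN\tilde L_\nu(\tau)}\,b(\nu).
\]
The multiplier $(-1)^\ell$ is the antipodal map. By \eqref{Ltilde}, the remaining factor is smooth at scale $\lambda^{-\eta}q$ for every $\eta>0$. By finite speed of propagation on the sphere, $g_{N,\tau}(\omega)$ is negligible unless $|\omega\wedge v|\la s+1/q$.

Finally, $g_{N,\tau}$ is a polynomial of degree $O(\lambda r)$, while the phase $\tau x\cdot\omega$ has a gradient of length $\tau|x\wedge\omega|$ on the sphere. Recall that $s\geq\lambda^{-1/2}$. Integration by parts in $\omega$ shows that $E_\tau g_{N,\tau}(x)$ is negligible unless $|x\wedge v|\la r+s+1/q$. Thus $w$ is negligible unless $|x_2|\la\sigma+1/q$, and \eqref{claim} is proved.

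\subsection{Transverse waves for $M\geq\lambda^\e$}
Here $\rho=T=1/M$. Only points with $||x|-1|\la T$ and $||y|-1|\la T$ matter in the kernel $K(x,y)$. Set
\[
\Theta(t)=L_\nu(\tau t)-L_\nu(\tau)=\int_1^t\tau L'_\nu(\tau u)\,du .
\]
When $\tau$ is a zero of $J_\nu$, we have $J_\nu(\tau t)=\pm A_\nu(\tau t)\sin\Theta(t)$, with a sign independent of $t$. On the degree $\ell$, the kernel of $K$ is therefore $\chi(x)(|x||y|)^{-1/2}$ times the left hand side of \eqref{poisson}, with
\[
G(\tau)=\tau\,m(\tau)\,b(\nu)\,A_\nu(\tau|x|)A_\nu(\tau|y|)\sin\Theta(|x|)\sin\Theta(|y|).
\]
By Lemma \ref{debye}, $|\partial^\alpha_{\nu,\tau}\Theta|\la T\lambda^{1-|\alpha|}$. So $G$ is smooth in $\tau$ at scale $\lambda^{-\eta}M$, and the terms $N\neq0$ in \eqref{poisson} are negligible.

By \eqref{hankel}, $A_\nu$ and $\Theta$ are even in $\nu$. In particular $|\partial_\nu\Theta|\la Tr$. Since $\lambda Tr^2\geq1$, the term $N=0$ extends to an even function of $\nu$ that is smooth at scale $\lambda^{-\eta}/(Tr)$. By finite speed of propagation on the sphere, $K(x,y)$ is negligible unless the angle between $x$ and $y$ is $\la Tr$.

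The point $x_0$ lies on the $x_1$ axis, near the unit sphere. Hence $|v_2|\lesssim|z_0|$, and $\psi$ is negligible unless $|x_2|\la T\sigma$. By \eqref{rsigma}, the same is true of $w$ in $Q$. We may take $\mathcal A=T^2\sigma$ and $\mathfrak m=1$, and \eqref{tocheck} holds. This ends the proof of Proposition \ref{packet}.\qed

\section{Bochner--Riesz estimates}

Two regimes remain in Proposition \ref{main}. We treat them for $d=2$ and $d=3$ together, and then prove the theorems.

\subsection{The gallery mode regime}\label{gallery}
Let $u=m(\Lambda)b_0f$. We first show that the kernel of $m(\Lambda)b_0$ is negligible unless
\begin{equation}\label{galloc}
1-|x|,\ 1-|y|\lesssim\theta_0^2,\qquad\operatorname{angle}(x,y)\la T,\qquad\big||x|-|y|\big|\la\frac{\lambda^{3\e}}{\lambda\theta_0}.
\end{equation}
The first condition comes from \eqref{kapteyn}. The second comes from finite speed of propagation for $m(\Lambda)$ and for $b_0(\nu)$, as $\lambda\theta_0^2\geq M$. If $M\leq\lambda^{1/3}$, the third follows from the first. Otherwise consider, on the degree $\ell$, the operator $P_\ell=-\Delta-\ell(\ell+d-2)\geq0$. Its wave equation has speed one in $|x|$. We have $m(\Lambda)=F(\sqrt{P_\ell})$, where
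\[
F(\xi)=m\big(\sqrt{\xi^2+\ell(\ell+d-2)}\big)
\]
is even, supported in $|\xi|\lesssim\lambda\theta_0$ and smooth at scale $M/\theta_0=\lambda^{1-2\e}\theta_0$. This gives the third condition.

By \eqref{galloc}, we may assume that $f$ is supported in a set of volume $\la\lambda^{3\e}T^{d-1}/(\lambda\theta_0)$.

Next, the degrees present in $u$ are covered by $O(\lambda^{3\e})$ intervals of length $1/T$. For $M\geq\lambda^{1/3}$ this is true of the whole support of $b_0$. For $M\leq\lambda^{1/3}$, Lemma \ref{debye} and the monotonicity of $L_\nu$ show that only the zeros $j_{|\nu|,k}$ with $k\lesssim\lambda\theta_0^3=\lambda^{3\e}$ occur. By the min-max principle, $j_{\nu,k}^2-\nu^2$ increases with $\nu\geq0$. So, for each $k$, the condition $|j_{|\nu|,k}-\lambda|\leq M$ confines $|\nu|$ to an interval of length $O(M)$.

For a function $g$ on $S^{d-1}$ with degrees in one such interval,
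\[
\|g\|_p\lesssim(\lambda T)^{\delta_d}\,T^{-(d-1)\kappa}\|g\|_2 .
\]
For $d=2$ this is Bernstein's inequality. For $d=3$, it follows by interpolation from $\|g\|_6\lesssim\lambda^{1/6}T^{-1/2}\|g\|_2$, a consequence of the bound $\|Y\|_6\lesssim\ell^{1/6}\|Y\|_2$ of \cite{So86}.

Finally, $P_\ell\lesssim(\lambda\theta_0)^2$ on the spectrum of $u$, so that $\|\partial_{|x|}u\|_2\lesssim\lambda\theta_0\|u\|_2$. The one dimensional Gagliardo--Nirenberg inequality, for functions with values in $L^2(S^{d-1})$, now gives
\[
\|u\|_p\lesssim\lambda^{3\e}(\lambda T)^{\delta_d}\big(\lambda\theta_0T^{1-d}\big)^\kappa\|f\|_2\la\lambda^{6\e}(\lambda T)^{\delta_d}\|f\|_p .
\]
Together with \eqref{goal2} and \eqref{goal3}, this proves Proposition \ref{main} for $M\leq\lambda^{1-\e_0}$.

\subsection{The flat regime: $M\geq\lambda^{1-\e_0}$}\label{flat}
Let $R=\lambda/M\leq\lambda^{\e_0}$. Here we may not lose any power of $\lambda$. Dilate $\Omega$ by $\lambda$, so that the multiplier becomes an even function $F$, of bounded support and smooth at scale $1/R$. By the heat kernel bound, such multipliers are uniformly bounded from $L^2$ to $L^\infty$.

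In the cosine formula for $F$, the times $|t|\sim2^k\geq R^2$ give a kernel of size $O(2^{-kn})$ for every $n$, supported in $|x-y|\lesssim2^k$. Their sum is uniformly bounded on $L^p$. What is left depends only on the geometry at distance $O(R^2)$ from the source. We may thus assume that $f$ is supported in a ball of radius $R^2$, and modify the operator outside a fixed multiple of this ball.

Away from the boundary the Euclidean estimate applies. Near the boundary, we flatten it by a map $(x',x_d)\mapsto(x',x_d-\varphi(x'))$, which preserves volume. This reduces us to a Dirichlet operator $P_a=-\operatorname{div}a\nabla$ on a half-space, with $a=\mathrm{Id}+O(R^2/\lambda)$ everywhere. The resolvent identity and the Helffer--Sj\"ostrand formula give
\[
\big\|F(\sqrt{P_a})-F(\sqrt{P_{\mathrm{Id}}})\big\|_{L^2\to L^2}\lesssim R^C/\lambda ,
\]
with $C$ absolute. We interpolate with the $L^2\to L^\infty$ bound and use H\"older's inequality on the support of $f$. The difference has norm $O(R^{C'}\lambda^{-2/p})$ on $L^p$, which is $O(1)$ if $\e_0$ is small. By odd reflection, $F(\sqrt{P_{\mathrm{Id}}})$ satisfies the Euclidean estimate. Proposition \ref{main} is proved.\qed

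\subsection{Upper bounds in Theorems \ref{thm1} and \ref{thm2}}\label{conclusion}
Write
\[
\Big(1-\frac{\tau^2}{\lambda^2}\Big)_+^\delta=m_0(\tau/\lambda)+\sum_{k\geq1}2^{-k\delta}m_k(\tau)\qquad(\tau\geq0),
\]
where $m_0\in C_0^\infty$ is even and $m_k$ is as in Proposition \ref{main}, with $M=2^{-k}\lambda$. The operator $m_0(\Lambda/\lambda)$ is uniformly bounded on $L^p$, by the dyadic decomposition in time used in Section \ref{flat}. By \eqref{bump}, the series converges in operator norm, uniformly in $\lambda$, as soon as $\delta>\delta_d$.

Hence $\delta_\Omega(4)=0$ on the disc, and $\delta_\Omega(10/3)\leq1/10$ on the ball. We also have $\delta_\Omega(2)=0$, and $\delta_\Omega(\infty)\leq(d-1)/2$ by \cite{So02}. The index is invariant under duality, and it is a convex function of $1/p$ by Stein's interpolation theorem \cite{St}. This gives the upper bounds for all $p$. The lower bounds are contained in Theorem \ref{thm3}.

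\subsection{Counterexamples: proof of Theorem \ref{thm3}}\label{counter}
Now $\Omega\subset\R^d$ is any smooth bounded domain, and by duality we take $p\geq2$. Assume that $S_\lambda^\delta$ is uniformly bounded on $L^p$, and let $\zeta=\lambda+i$. The Beta integral gives
\[
(-\Delta-\zeta^2)^{-1}=(1+\delta)\int_0^\infty t^\delta\,(t-\zeta^2)^{-2-\delta}\,S^\delta_{\sqrt t}\,dt .
\]
Therefore, for smooth $u$ vanishing on $\partial\Omega$,
\begin{equation}\label{resolvent}
\|u\|_p\lesssim\lambda^\delta\|f\|_p,\qquad f=\lambda^{-1}(\Delta+\zeta^2)u .
\end{equation}
By the Marcinkiewicz--Zygmund theorem, \eqref{resolvent} extends to functions with values in a Hilbert space.

For the first inequality, assume that $0\in\Omega$. Take $u=\chi(x)\int_{S^{d-1}}e^{i\zeta x\cdot\omega}d\omega$, with $\chi\in C_0^\infty(\Omega)$ equal to $1$ near $0$. Then $\|u\|_p\gtrsim\lambda^{-d/p}$ and $|f|\lesssim\lambda^{-(d-1)/2}$. This forces $\delta\geq d\kappa-1/2$.

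Now let $d\geq3$. At a point of $\overline\Omega$ farthest from the origin, $\partial\Omega$ is strictly convex. Let $H$ be a hyperplane parallel to the tangent plane there, cutting off a small cap. Let $e$ be its unit normal, and let $n(z)$ be the unit normal to $\partial\Omega$. Then $H\cap\overline\Omega$ is a convex body, $H$ is transverse to $\partial\Omega$, and $n\cdot e\neq0$ on $\Gamma=H\cap\partial\Omega$.

We continue each chord $\gamma$ of this body by reflection at both ends. Let $X_\pm(\gamma,t)$ be the point at a small distance $t>0$ along either reflected segment.

\begin{lemma}\label{subm}
For an open dense set of chords, both maps $(\gamma,t)\mapsto X_\pm(\gamma,t)\in\R^d$ are submersions.
\end{lemma}
\begin{proof}
It suffices to consider one end $z\in\Gamma$. Let $v\perp e$ be the direction in which the chord arrives at $z$, and let $y=tv$. The map is $(z,y)\mapsto z+\mathsf R_zy$, where $\mathsf R_zy=y-2(y\cdot n)n$. The derivatives in $y$ span the hyperplane normal to $\mathsf R_ze$.

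Let $\xi$ be a nonzero vector tangent to $\Gamma$ at $z$. It exists because $d\geq3$, and $\xi=\mathsf R_z\xi$ lies in that hyperplane. The derivative in the direction $\xi$ thus has normal component $(\partial_\xi\mathsf R_z)y\cdot\mathsf R_ze$. This is a linear form in $y\in e^\perp$. Its value at $y=\xi$ is $2(\partial_\xi n\cdot\xi)(n\cdot e)$, which is nonzero by strict convexity. So the form vanishes only on a hyperplane of $e^\perp$.
\end{proof}

Fix a small compact neighborhood $\mathcal C$ of such a chord, with a smooth measure $d\gamma$, and a small $t_0>0$. For $\gamma\in\mathcal C$ we use Gaussian beams $u_-,u_0,u_+$ of frequency $\zeta$ along the three segments \cite{Ra}; see \cite{KS} for the version with reflections and complex frequency. The reflections are transverse, so the construction is uniform in $\gamma$ and has the following properties, with $k$ as large as we wish.
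\begin{itemize}
\item Each beam is supported near its segment and has the form $e^{i\zeta\varphi}a$. Here $\operatorname{Im}\varphi$ is comparable to the squared distance to the ray, and $|a|\sim1$ on the ray.
\item Each beam solves $(\Delta+\zeta^2)u=O(\lambda^{-k})$.
\item Near the two reflection points, the boundary values of $u_0+u_\pm$ are $O(\lambda^{-k})$ in $C^2$.
\end{itemize}
We cut off $u_\pm$ smoothly in the region $t_0\leq t\leq2t_0$, add the three beams, and correct the sum by $O(\lambda^{-k})$ so that it vanishes on $\partial\Omega$. Call the result $u_\gamma$, and let $f_\gamma=\lambda^{-1}(\Delta+\zeta^2)u_\gamma$. Only the cut-offs contribute significantly to $f_\gamma$, so that
\[
|f_\gamma(x)|^2\lesssim\lambda^{1/2}\sum_\pm\int_{t_0/2}^{3t_0}e^{-c\lambda|x-X_\pm(\gamma,t)|^2}dt+\lambda^{-d}.
\]
By Lemma \ref{subm}, $\int_{\mathcal C}|f_\gamma(x)|^2d\gamma\lesssim\lambda^{-(d-1)/2}$ for every $x$.

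On the other hand, all the chords lie in $H$. Let $\Sigma$ be the part of $\Omega$ within $\lambda^{-1/2}$ of $H$. The middle beam gives $\int_\Sigma|u_\gamma|^2\gtrsim\lambda^{-(d-1)/2}$ for every $\gamma$. Since $|\Sigma|\lesssim\lambda^{-1/2}$, H\"older's inequality yields
\[
\Big\|\Big(\int_{\mathcal C}|u_\gamma|^2d\gamma\Big)^{1/2}\Big\|_p\gtrsim\lambda^{\kappa/2}\lambda^{-(d-1)/4}\gtrsim\lambda^{\kappa/2}\Big\|\Big(\int_{\mathcal C}|f_\gamma|^2d\gamma\Big)^{1/2}\Big\|_p .
\]
Comparing with \eqref{resolvent} gives $\delta\geq\kappa/2$. This proves Theorem \ref{thm3}, and with it Theorems \ref{thm1} and \ref{thm2}.\qed

\end{document}
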